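\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\mc}{\mathcal}
\newcommand{\ii}{{\mathrm{i}}}
\newcommand{\dd}{\,{\mathrm{d}}}
\newcommand{\ee}{{\mathrm{e}}}
\newcommand{\bbo}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\exend}{\hfill $\Diamond$}

\begin{document}

\title{Singular Spectrum for Step Cocycles over Irrational Rotations}
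\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every extension of an irrational rotation by a step function with values in a compact group has purely singular spectrum. There is no condition on the rotation number, on the positions of the discontinuities or on the group. In fact, the correlations of a non-zero function never tend to zero. For matrix-valued cocycles, we obtain a lower bound that depends only on the size of the matrices and the number of discontinuities. As a consequence, the straight-line flow on any branched cover of a flat torus, and so on any square-tiled surface, has singular spectrum in every direction. The proof rests on a finite-dimensional linear recursion for the autocorrelation, which can be run both forwards and backwards.
\end{abstract}

\maketitle

\section{Introduction}

Group extensions of systems with discrete spectrum are a classical source of Lebesgue spectrum in zero entropy. Over the dyadic odometer, there are the Rudin--Shapiro system \cite{Queffelec} and the two-point extensions of Mathew and Nadkarni \cite{MN}. The spin substitution of Ma\~nibo, Rust and Walton \cite[Sec.~4.3]{MRW} is a version with spins in the circle. Over an irrational rotation, Lebesgue spectrum occurs for Anzai's cocycle $\ee^{2\pi\ii x}$ \cite{Anzai}, and Helson and Parry \cite{HP} showed that it occurs for suitable measurable cocycles with values $\pm1$.

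This leaves the problem of whether a \emph{step function}, with only finitely many discontinuities, can produce an absolutely continuous component over a rotation. When the group is finite, the extension is an interval exchange transformation. The problem then becomes a case of the well-known open question of whether an interval exchange can have non-singular spectrum; see \cite{KL} for background. Veech \cite{Veech84} proved that almost every interval exchange is rigid, hence singular, but finite extensions of rotations lie in a null set of parameters. Katok \cite{Katok} proved that no interval exchange is mixing. His argument gives partial rigidity, which is compatible with a Lebesgue component, as the Rudin--Shapiro system shows.

Step cocycles have been studied since the work of Veech \cite{Veech69}; see \cite{Riley,Merrill,GP} for their spectra, cohomology and eigenvalues. The usual route to singularity is to find a non-zero weak limit of powers of the associated operator along denominators of the rotation number. By a pigeonhole argument, multiples of the denominators always give one when the partial quotients are unbounded. For arbitrary rotation numbers, the closest results we know concern scalar cocycles. Gabriel, Lema\'nczyk and Liardet \cite{GLL} proved singularity for absolutely continuous cocycles of degree zero. Iwanik, Lema\'nczyk and Mauduit \cite{ILM} proved it for piecewise absolutely continuous cocycles with a single discontinuity whose jump is not an integer. With several jumps, the limit along the denominators can vanish, as in Example~\ref{ex:half}.

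In this work, we solve the problem for all step cocycles. Theorem~\ref{thm:main} shows that, for every irrational rotation and every step function with values in a unitary group, the correlations of any non-zero vector stay bounded away from zero along some sequence of times. The bound depends only on the size of the matrices and the number of jumps. Singularity of all compact group extensions by step functions follows in Corollary~\ref{coro:group}, and Corollary~\ref{coro:ac} extends the theorem of \cite{GLL} to cocycles with jumps. In Theorem~\ref{thm:flow}, we deduce singularity in \emph{every} direction for flows on torus covers. To our knowledge, these statements are new even for two-point extensions. We do not settle the question for general interval exchanges.

The strategy comes from \cite[Prop.~4.1]{MRW}, which builds on \cite{BG-squiral}; see \cite{BGa,BGKMM} for the wider use of such renormalisation arguments. There, the letters of a substitution lie in a compact group and the characters serve as weights. The autocorrelation coefficients then obey an exact linear recursion. The Riemann--Lebesgue lemma makes the absolutely continuous part of these coefficients vanish away from the origin, and the recursion makes it vanish at the origin as well.

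We follow the same two steps, although our systems need not be self-similar. Inducing on small intervals keeps us within a compact family of step cocycles (Proposition~\ref{prop:induce}), and this replaces self-similarity in the first step. For the second step, we show that the autocorrelation of a step cocycle obeys a finite-dimensional linear recursion, driven by the rotation, in both directions of time (Proposition~\ref{prop:recursion}). This reversibility is the new ingredient. It forces the coefficient at the origin to be a linear combination of later ones (Theorem~\ref{thm:span}).

\section{Step cocycles over rotations}

\subsection{General theory}

Let $\T=\R/\Z$ with Lebesgue measure, and write $\|x\|_{\T}$ for the distance from $x$ to $0$ in $\T$. Arcs $[a,b)\subset\T$ are half-open and positively oriented. The \emph{arcs of} a finite set $B\subset\T$ are those between consecutive points of $B$. A \emph{step function} is a function on $\T$ that is constant on the arcs of some finite set. We write $\Mat_d$ for the complex $d\times d$ matrices with the operator norm, and $U(d)$ for the unitary group.

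\begin{definition}
A \emph{step cocycle} is a pair $(\alpha,\varphi)$, where $\alpha\in\T$ and $\varphi\colon\T\to U(d)$ is a step function. Its iterates $\varphi_n$, for $n\in\Z$, are determined by $\varphi_0=I$ and $\varphi_{n+1}(x)=\varphi_n(x)\varphi(x+n\alpha)$. The associated unitary operator on $L^2(\T;\C^d)$ is
\[
(Vf)(x)=\varphi(x)f(x+\alpha).
\]
\end{definition}

One has $\varphi_{n+l}(x)=\varphi_n(x)\varphi_l(x+n\alpha)$ and $V^nf(x)=\varphi_n(x)f(x+n\alpha)$ for all $n,l\in\Z$. An \emph{invariant projection} is a measurable field $\varPi(x)$ of orthogonal projections of $\C^d$ which, as a multiplication operator, commutes with $V$. Equivalently,
\begin{equation}\label{eq:invproj}
\varPi(x+l\alpha)=\varphi_l(x)^{-1}\varPi(x)\varphi_l(x)\qquad\text{for all } l\in\Z \text{ and almost all } x.
\end{equation}
When $\alpha$ is irrational, the rank of $\varPi(x)$ is almost everywhere constant by ergodicity, and we denote it by $\rank\varPi$.

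We will keep track of all correlations between step functions at once. For a finite set $B\subset\T$, let $\mc S(B)$ be the finite-dimensional space of functions $\varTheta\colon\T^2\to\Mat_d$ that are constant on each product of two arcs of $B$. We call such functions \emph{kernels}.

\begin{definition}
The \emph{autocorrelation coefficients} of a step cocycle $(\beta,\psi)$ are the linear functionals on kernels given by
\[
\eta_m(\varTheta)=\int_{\T}\tr\big(\psi_m(x)\,\varTheta(x,x+m\beta)\big)\dd x,\qquad m\in\Z.
\]
\end{definition}

For instance, if $f,g\colon\T\to\C^d$ are step functions and $\varTheta(x,y)=f(y)g(x)^*$, then $\eta_m(\varTheta)=\langle V^mf,g\rangle$, where $V$ is the operator of $(\beta,\psi)$.

\subsection{Inducing on small intervals}

We now show that certain long-range correlations of a step cocycle are short-range correlations of another one, of bounded complexity.

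\begin{definition}
Let $\mc D(d,K)$ be the set of all data that consist of a point $\beta\in\T$, numbers $0=t_0\leqslant t_1\leqslant\cdots\leqslant t_K=1$, and matrices $U_i\in U(d)$ and $X_{ij}\in\Mat_d$ with $\|X_{ij}\|\leqslant 2$, for $1\leqslant i,j\leqslant K$, such that
\[
\Big|\sum_{i=1}^K(t_i-t_{i-1})\tr X_{ii}\Big|\geqslant 1.
\]
A datum defines a step cocycle $(\beta,\psi)$ and a kernel $\varTheta$, where $\psi=U_i$ on $[t_{i-1},t_i)$ and $\varTheta=X_{ij}$ on $[t_{i-1},t_i)\times[t_{j-1},t_j)$. We denote it by $(\beta,\psi,\varTheta)$. The last condition says that $|\eta_0(\varTheta)|\geqslant1$.
\end{definition}

\begin{lem}\label{lem:compact}
The space $\mc D(d,K)$ is compact, and $\eta_m(\varTheta)$ is a continuous function on it for each $m\geqslant0$.
\end{lem}

\begin{proof}
The space is a closed subset of a product of compact sets. Suppose that a sequence of data converges to $(\beta,\psi,\varTheta)$. The integrands that define $\eta_m$ are bounded by $2d$. They converge at every $x$ for which none of $x,x+\beta,\ldots,x+m\beta$ is one of the points $t_i$ of the limit. Continuity follows by dominated convergence.
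\end{proof}

Let $\alpha$ be irrational, with convergents $p_k/q_k$. For even $k\geqslant2$, set
\[
\delta_k=p_{k-1}-q_{k-1}\alpha>0,\qquad \beta_k=\frac{q_k\alpha-p_k}{\delta_k}\in(0,1).
\]
We use two standard properties of continued fractions,
\begin{equation}\label{eq:cf}
q_k\delta_k+q_{k-1}\beta_k\delta_k=1\qquad\text{and}\qquad \|l\alpha\|_{\T}\geqslant\delta_k\quad\text{for }0<|l|<q_k.
\end{equation}
For $m\geqslant1$, let $j_k(m)\in\{0,\ldots,m\}$ be an integer nearest to $m\beta_k$, and put
\[
n_k(m)=mq_k+j_k(m)q_{k-1}.
\]
Then $n_k(m)\geqslant q_k$ and $\|n_k(m)\alpha\|_{\T}\leqslant\delta_k$.

\begin{prop}\label{prop:induce}
Let $(\alpha,\varphi)$ be a step cocycle with $\alpha$ irrational and at most $N$ discontinuities, and let $\varPi\neq0$ be an invariant projection. Then there are data $(\beta_k,\psi^{(k)},\varTheta^{(k)})\in\mc D(d,4N+4)$ and numbers $\varepsilon_k\to0$, indexed by even $k\geqslant 2$, such that
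\[
\Big|\int_{\T}\tr\big(\varPi(x)\varphi_{n_k(m)}(x)\big)\dd x-\eta^{(k)}_m\big(\varTheta^{(k)}\big)\Big|\leqslant\varepsilon_k
\]
for all $m\geqslant1$ with $\|m\beta_k\|_{\T}<\frac14$. Here, $\eta^{(k)}_m$ refers to the cocycle $(\beta_k,\psi^{(k)})$.
\end{prop}

\begin{proof}
Fix a Lebesgue point $x_0$ of $\varPi$ at which $\varPi(x_0)$ is a non-zero projection. Write $q=q_k$, $q'=q_{k-1}$, $\delta=\delta_k$ and $\beta=\beta_k$. We parametrise $J=[x_0,x_0+\delta)$ by $x(u)=x_0+\delta u$ with $u\in[0,1)$. Set
\[
h(u)=\begin{cases} q, & u<1-\beta,\\ q+q', & u\geqslant1-\beta.\end{cases}
\]
Then $x(u)+h(u)\alpha=x(\{u+\beta\})$, where $\{\cdot\}$ is the fractional part. By Eq.~\eqref{eq:cf}, one has $\delta\int_0^1h(u)\dd u=1$. By Kac's formula, $h$ is therefore almost everywhere the first return time to $J$. Hence, up to a null set, every point of $\T$ is uniquely of the form $x(u)+l\alpha$ with $0\leqslant l<h(u)$. Define $\psi(u)=\varphi_{h(u)}(x(u))$.

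Let $m\geqslant 1$ satisfy $\|m\beta\|_{\T}<\frac14$, and put $n=n_k(m)$ and $u'=\{u+m\beta\}$. The $m$th return time of $x(u)$ is
\[
mq+\lfloor u+m\beta\rfloor q'=n+\epsilon q',\qquad\text{where }\epsilon=\lfloor u+m\beta-j_k(m)\rfloor .
\]
Since $|m\beta-j_k(m)|<\frac14$, we have $\epsilon=\epsilon(u,u')$ for the function
\[
\epsilon(u,u')=\begin{cases} 1, & u\geqslant\frac34\text{ and }u'<\frac14,\\ -1, & u<\frac14\text{ and }u'\geqslant\frac34,\\ 0, & \text{otherwise},\end{cases}
\]
which does not depend on $m$. It follows that $\psi_m(u)=\varphi_{n+\epsilon q'}(x(u))$, and so
\[
\varphi_n(x(u)+l\alpha)=\varphi_l(x(u))^{-1}\varphi_{n+l}(x(u))=\varphi_l(x(u))^{-1}\,\psi_m(u)\,\varphi_{l-\epsilon q'}(x(u')).
\]
We multiply this on the left by $\varPi(x(u)+l\alpha)$, use Eq.~\eqref{eq:invproj}, take the trace and sum over the tower. This yields
\begin{equation}\label{eq:tower}
\int_{\T}\tr(\varPi\varphi_n)\dd x=\int_0^1\tr\big(\psi_m(u)\,\varXi(u,\{u+m\beta\})\,\varPi(x(u))\big)\dd u,
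\end{equation}
where
\[
\varXi(u,u')=\delta\sum_{l=0}^{h(u)-1}\varphi_{l-\epsilon(u,u')q'}(x(u'))\,\varphi_l(x(u))^{-1}.
\]
Note that $\|\varXi\|\leqslant\delta(q+q')\leqslant2$ and $\varXi(u,u)=\delta h(u)I$.

Only the functions $\varphi_l$ with $-q\leqslant l\leqslant3q$ occur in $\psi$ and $\varXi$. Their discontinuities lie among the points $b-i\alpha$, where $b$ is a discontinuity of $\varphi$ and $-q\leqslant i<3q$. For fixed $b$, any $q$ consecutive values of $i$ give at most one point of $J$, by Eq.~\eqref{eq:cf}. So there are at most $4N$ such points in $J$. Together with $\frac14$, $\frac34$ and $1-\beta$, they cut $[0,1)$ into at most $4N+4$ intervals. The function $\psi$ is constant on each of these, and $\varXi$ is constant on each product of two of them.

Now let $\psi^{(k)}=\psi$ and $\varTheta^{(k)}=\varXi\,\varPi(x_0)$. Then $\eta^{(k)}_0(\varTheta^{(k)})=\tr\varPi(x_0)\geqslant1$, so we have a datum in $\mc D(d,4N+4)$. By Eq.~\eqref{eq:tower}, the claimed inequality holds with
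\[
\varepsilon_k=2d\int_0^1\|\varPi(x_0+\delta_ku)-\varPi(x_0)\|\dd u,
\]
which tends to $0$ by the choice of $x_0$.
\end{proof}

\section{Spectral theory}

\subsection{Dynamical spectrum}

Let $U$ be a unitary operator on a separable Hilbert space. The \emph{spectral measure} of a vector $f$ is the positive measure $\rho_f$ on $\T$ with $\langle U^nf,f\rangle=\int\ee^{2\pi\ii nt}\dd\rho_f(t)$ for all $n\in\Z$. The operator has \emph{singular spectrum} if every $\rho_f$ is singular with respect to Lebesgue measure. For a measure-preserving transformation or flow, these notions refer to the Koopman operators. We refer to \cite{Queffelec,KL} for the general theory.

We call $f$ a \emph{mixing vector} if $\langle U^nf,f\rangle\to0$ as $n\to\infty$. If the Fourier coefficients of a positive measure tend to zero, so do those of every measure that is absolutely continuous with respect to it. Thus, the projection of a mixing vector to a reducing subspace is again mixing. By the Riemann--Lebesgue lemma, every vector with absolutely continuous spectral measure is mixing. In particular, an operator without non-zero mixing vectors has singular spectrum.

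\subsection{Weak limits of powers}

Write $\mc W(U)$ for the set of limits, in the weak operator topology, of sequences $U^{n_k}$ with $n_k\to+\infty$. This topology is compact and metrisable on the unit ball. The next two lemmas are standard, and we include their short proofs.

\begin{lem}\label{lem:square}
If $A\in\mc W(U)$, then $A^*A\in\mc W(U)$.
\end{lem}

\begin{proof}
Let $U^{n_k}\to A$. For fixed $l$, we have $U^{n_k-n_l}\to U^{-n_l}A$ and $n_k-n_l\to+\infty$ as $k\to\infty$. Moreover, $U^{-n_l}A\to A^*A$ as $l\to\infty$. A diagonal argument gives the claim.
\end{proof}

\begin{lem}\label{lem:limits}
Let $V$ be the operator of a step cocycle $(\alpha,\varphi)$ with $\alpha$ irrational. For $1\leqslant m\leqslant M$, suppose that $V^{n_k(m)}\to A_m$ weakly along integers with $\|n_k(m)\alpha\|_{\T}\to0$. Then there are $s\leqslant d$ mutually orthogonal non-zero invariant projections $\varPi_1,\ldots,\varPi_s$ with sum $\Id$, and numbers $\kappa_{mi}\in\C$, such that
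\[
A_m=\sum_{i=1}^s\kappa_{mi}\varPi_i\qquad\text{and}\qquad\lim_{k\to\infty}\int_{\T}\tr\big(\varPi_i\,\varphi_{n_k(m)}\big)\dd x=\kappa_{mi}\rank\varPi_i .
\]
\end{lem}

\begin{proof}
Let $Z$ be multiplication by $\ee^{2\pi\ii x}$. From $V^nZ=\ee^{2\pi\ii n\alpha}ZV^n$, we see that $A_m$ commutes with $Z$. Hence, $A_m$ is multiplication by a bounded matrix-valued function. It also belongs to the abelian von Neumann algebra generated by $V$. So the $A_m$ generate a unital abelian von Neumann algebra in which every projection is an invariant projection. Non-zero invariant projections have rank at least one, so at most $d$ of them can be mutually orthogonal. The algebra is therefore spanned by its minimal projections $\varPi_1,\ldots,\varPi_s$ with $s\leqslant d$, which gives the first formula.

For the second, regard the standard basis vectors $e_1,\ldots,e_d$ as constant functions. Eq.~\eqref{eq:invproj} gives $\int\tr(\varPi_i\varphi_n)\dd x=\sum_a\langle V^n\varPi_ie_a,e_a\rangle$, and we pass to the limit.
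\end{proof}

\begin{example}\label{ex:half}
Let $d=1$, and let $\varphi$ be $1$ on $[0,\frac12)$ and $-1$ on $[\frac12,1)$. Since $\varphi_n(x+\frac12)=(-1)^n\varphi_n(x)$, we have $\int\varphi_n\dd x=0$ for odd $n$. All denominators $q_k$ of $\alpha=1/\sqrt2=[0;1,2,2,\ldots]$ are odd. By Lemma~\ref{lem:limits}, $V^{q_k}\to0$ weakly. The denominators alone thus carry no information in this case. \exend
\end{example}

\section{Autocorrelation and spectrum of step cocycles}

\subsection{A reversible recursion}

In this section, $(\beta,\psi)$ is a step cocycle with autocorrelation coefficients $\eta_m$. For a kernel $\varTheta$, define
\begin{align*}
\varTheta^{+}(x,y)&=\psi(y)\,\varTheta(x,y+\beta),\\
\varTheta^{-}(x,y)&=\psi(y-\beta)^{-1}\,\varTheta(x,y-\beta),\\
\varTheta^{\sharp}(x,y)&=\psi(y)\,\varTheta(x+\beta,y+\beta)\,\psi(x)^{-1}.
\end{align*}
For all $m\in\Z$, one has
\begin{equation}\label{eq:relations}
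\eta_{m\pm1}(\varTheta)=\eta_m(\varTheta^{\pm})\qquad\text{and}\qquad\eta_m(\varTheta^{\sharp})=\eta_m(\varTheta).
\end{equation}
The first identity follows from $\psi_{m+1}(x)=\psi_m(x)\psi(x+m\beta)$. For the second, replace $x$ by $x+\beta$ in the integral for $\eta_m(\varTheta)$ and use $\psi_m(x+\beta)=\psi(x)^{-1}\psi_m(x)\psi(x+m\beta)$.

The first identity is not yet a closed recursion, because $\varTheta^\pm$ has more discontinuities than $\varTheta$. We use the second identity to remove them. Fix a finite set $B\subset\T$ that contains $0$, $\beta$ and the discontinuities of $\psi$, and whose arcs are all shorter than $\frac12$. Put
\[
B_1=B\cup(B+\beta)\cup(B-\beta),\qquad B_2=B_1\cup(B_1-\beta).
\]
Then $\varTheta^\pm\in\mc S(B_1)$ for $\varTheta\in\mc S(B)$, and $\varLambda^\sharp\in\mc S(B_2)$ for $\varLambda\in\mc S(B_1)$. For $\tau\in\T$, let $L_\tau=\{(x,x+\tau)\mid x\in\T\}$.

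\begin{lem}\label{lem:reduce}
For every $\tau\in\T$ and every $\varOmega\in\mc S(B_1)$, there are $\varOmega_0\in\mc S(B)$ and $\varLambda\in\mc S(B_1)$ such that $\varOmega=\varOmega_0+\varLambda-\varLambda^\sharp$ on $L_\tau$.
\end{lem}

\begin{proof}
We parametrise $L_\tau$ by $x$, and set $P=B\cup(B-\tau)$ and $P_1=P\cup(P+\beta)\cup(P-\beta)$. Two arcs shorter than $\frac12$ meet in an arc or not at all. So the arcs of $P$ are exactly the non-empty sets $I\cap(I'-\tau)$, where $I$ and $I'$ are arcs of $B$. Restriction to $L_\tau$ therefore maps $\mc S(B)$ onto the space of $\Mat_d$-valued step functions with jumps only in $P$. In the same way, it maps $\mc S(B_1)$ onto the space of those with jumps only in $P_1$. On $L_\tau$, the operation $\sharp$ becomes
\[
v^\sharp(x)=\psi(x+\tau)\,v(x+\beta)\,\psi(x)^{-1},
\]
and both outer factors have their jumps in $P$.

Let $z\in P_1\setminus P$. It suffices to find a step function $v$ with jumps in $P_1$ such that $v-v^\sharp$ has a prescribed jump at $z$ and no other jump outside $P$. Indeed, subtracting one such function for each $z$ from the restriction of $\varOmega$ leaves a function with jumps only in $P$. Recall that $0,\beta\in P$, and let $X\in\Mat_d$.

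If $z=p+\beta$ with $p\in P$, take $v=X\bbo_{[\beta,z)}$. Then $v^\sharp(x)=\psi(x+\tau)X\psi(x)^{-1}\bbo_{[0,p)}(x)$ has jumps only in $P$. The only jump of $v-v^\sharp$ outside $P$ is at $z$, and it equals $-X$.

If $z=p-\beta$ with $p\in P$, take $v=X\bbo_{[\beta,p)}$, which has jumps only in $P$. Then $v^\sharp(x)=\psi(x+\tau)X\psi(x)^{-1}\bbo_{[0,z)}(x)$. The only jump of $v-v^\sharp$ outside $P$ is at $z$, and it equals $\psi(z+\tau)X\psi(z)^{-1}$.

In both cases, the jump at $z$ can be prescribed by the choice of $X$.
\end{proof}

From now on, we regard $\eta_m$ as a vector in the finite-dimensional dual space $E=\mc S(B)^*$. We call the closures of the arcs of the difference set $B_2-B_2$ the \emph{cells}.

\begin{prop}\label{prop:recursion}
For each cell $C$, there are linear maps $F_C^+,F_C^-\colon E\to E$ such that
\[
\eta_{m+1}=F_C^+\eta_m\qquad\text{and}\qquad\eta_{m-1}=F_C^-\eta_m
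\]
for all $m\in\Z$ with $m\beta\in C$.
\end{prop}

\begin{proof}
Fix $\tau$ in the interior of $C$. We claim that a kernel in $\mc S(B_2)$ that vanishes on $L_\tau$ also vanishes almost everywhere on $L_{\tau'}$, for every $\tau'\in C$. Let $I$ and $I'$ be arcs of $B_2$. The set of $\tau'$ for which $L_{\tau'}$ meets $I\times I'$ in positive length is an open arc with endpoints in $B_2-B_2$. If this open arc meets $C$, it contains the whole interior of $C$, and hence $\tau$. So every rectangle that $L_{\tau'}$ meets in positive length is also met by $L_\tau$, which proves the claim.

Apply Lemma~\ref{lem:reduce} to $\varOmega=\varTheta^\pm$, for each $\varTheta$ in a basis of $\mc S(B)$, and extend $\varTheta\mapsto\varOmega_0$ to a linear map $\varPhi^\pm\colon\mc S(B)\to\mc S(B)$. For each $\varTheta\in\mc S(B)$, there is then some $\varLambda\in\mc S(B_1)$ such that the kernel
\[
\varTheta^\pm-\varPhi^\pm\varTheta-\varLambda+\varLambda^\sharp\in\mc S(B_2)
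\]
vanishes on $L_\tau$. If $m\beta\in C$, it vanishes almost everywhere on $L_{m\beta}$, and so it is annihilated by $\eta_m$. By Eq.~\eqref{eq:relations}, this means that $\eta_{m\pm1}(\varTheta)=\eta_m(\varPhi^\pm\varTheta)$. We take $F_C^\pm$ to be the transpose of $\varPhi^\pm$.
\end{proof}

\begin{theorem}\label{thm:span}
Let $(\beta,\psi)$ be any step cocycle, let $\varTheta$ be a kernel and let $\varepsilon>0$. If $\eta_m(\varTheta)=0$ for all $m\geqslant1$ with $\|m\beta\|_{\T}<\varepsilon$, then $\eta_0(\varTheta)=0$.
\end{theorem}

\begin{proof}
Suppose first that $\beta$ is rational, with denominator $q$. For $j\geqslant1$, we have
\[
0=\eta_{jq}(\varTheta)=\int_{\T}\tr\big(\psi_q(x)^j\,\varTheta(x,x)\big)\dd x.
\]
The function $\psi_q$ takes finitely many values, all of them unitary. Hence, $\psi_q^j\to I$ uniformly along a sequence of positive integers $j$, and $\eta_0(\varTheta)=0$.

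Now let $\beta$ be irrational, and choose $B$ as above with $\varTheta\in\mc S(B)$. For $0<r<1$, set
\[
R_r=\big\{m\geqslant1\mid 0<\{m\beta\}<r\big\},\qquad S_r=\operatorname{span}\{\eta_m\mid m\in R_r\}\subseteq E.
\]
Each $R_r$ is non-empty, and the spaces $S_r$ shrink as $r$ decreases. As $E$ is finite-dimensional, there is an $r_0\leqslant\varepsilon$ such that $S_r$ is the same space $S$ for all $r\leqslant r_0$. Every element of $S$ annihilates $\varTheta$, so it is enough to show that $\eta_0\in S$.

Fix $j\in R_{r_0}$. Choose cells $C_0,\ldots,C_j$ and a number $0<r_1<r_0-\{j\beta\}$ such that $i\beta+[0,r_1)\subseteq C_i$ for $0\leqslant i\leqslant j$. Define
\[
F=F^+_{C_{j-1}}\cdots F^+_{C_1}F^+_{C_0}\qquad\text{and}\qquad F'=F^-_{C_1}F^-_{C_2}\cdots F^-_{C_j}.
\]
If $m\in R_{r_1}\cup\{0\}$, then $(m+i)\beta\in C_i$ for $0\leqslant i\leqslant j$. Proposition~\ref{prop:recursion} gives
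\begin{equation}\label{eq:both}
F\eta_m=\eta_{m+j}\qquad\text{and}\qquad F'\eta_{m+j}=\eta_m .
\end{equation}
The vectors $\eta_m$ with $m\in R_{r_1}$ span $S$, and $m+j\in R_{r_0}$ for these $m$. So Eq.~\eqref{eq:both} shows that $FS\subseteq S$ and that $F'F$ is the identity on $S$. Thus, $F$ is injective on $S$, whence $FS=S$ and $F'S=F'FS=S$. Finally, Eq.~\eqref{eq:both} with $m=0$ yields $\eta_0=F'\eta_j\in S$.
\end{proof}

\begin{remark}
The analogue of Theorem~\ref{thm:span} fails over the dyadic odometer. The balanced Rudin--Shapiro sequence has autocorrelation $1$ at the origin and $0$ everywhere else, and so does the spin substitution of \cite{MRW} for each odd character. These autocorrelations also obey finite-dimensional linear recursions, which pass from $m$ to $2m$ and $2m+1$. The difference is that those recursions cannot be reversed. \exend
\end{remark}

\begin{coro}\label{coro:uniform}
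For all $d$ and $K$, there are $M\geqslant1$ and $c_0>0$ with the following property. For every datum $(\beta,\psi,\varTheta)\in\mc D(d,K)$, there is some $1\leqslant m\leqslant M$ such that $\|m\beta\|_{\T}<\frac14$ and $|\eta_m(\varTheta)|>c_0$.
\end{coro}

\begin{proof}
For integers $m,l\geqslant1$, the conditions $\|m\beta\|_{\T}<\frac14$ and $|\eta_m(\varTheta)|>1/l$ define an open subset of $\mc D(d,K)$, by Lemma~\ref{lem:compact}. Since $\eta_0(\varTheta)\neq0$ for every datum, these sets cover $\mc D(d,K)$ by Theorem~\ref{thm:span}. Pass to a finite subcover.
\end{proof}

\subsection{Absence of absolutely continuous spectrum}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For all $d\geqslant1$ and $N\geqslant0$, there is a constant $c=c(d,N)>0$ with the following property. Let $\alpha$ be irrational, let $\varphi\colon\T\to U(d)$ be a step function with at most $N$ discontinuities, and let $V$ be the associated operator. Then there are $s\leqslant d$ mutually orthogonal invariant projections $\varPi_1,\ldots,\varPi_s$ with sum $\Id$, and positive operators $W_1,\ldots,W_s\in\mc W(V)$, such that $W_i\geqslant c\,\varPi_i$. Consequently,
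\begin{equation}\label{eq:main}
\limsup_{n\to\infty}\ \operatorname{Re}\langle V^nf,f\rangle\geqslant\frac cd\,\|f\|^2\qquad\text{for all }f\in L^2(\T;\C^d).
\end{equation}
In particular, $V$ has no non-zero mixing vector, and its spectrum is singular.
\end{theorem}

\begin{proof}
Take $M$ and $c_0$ from Corollary~\ref{coro:uniform} with $K=4N+4$. Choose a sequence of even $k$ along which $V^{n_k(m)}$ converges weakly to some $A_m$, for each $1\leqslant m\leqslant M$. Since $n_k(m)\to\infty$, we have $A_m\in\mc W(V)$. Since $\|n_k(m)\alpha\|_{\T}\to0$, Lemma~\ref{lem:limits} applies and gives $A_m=\sum_i\kappa_{mi}\varPi_i$.

Fix $i$, and apply Proposition~\ref{prop:induce} to $\varPi_i$. By Corollary~\ref{coro:uniform}, for every $k$ in our sequence there is some $1\leqslant m\leqslant M$ with
\[
\Big|\int_{\T}\tr\big(\varPi_i\,\varphi_{n_k(m)}\big)\dd x\Big|\geqslant c_0-\varepsilon_k.
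\]
One value $m=m(i)$ occurs for infinitely many $k$. For this value, Lemma~\ref{lem:limits} yields $|\kappa_{mi}|\rank\varPi_i\geqslant c_0$. Put $c=(c_0/d)^2$ and
\[
W_i=A_m^*A_m=\sum_{l=1}^s|\kappa_{ml}|^2\,\varPi_l .
\]
Then $W_i\geqslant c\,\varPi_i$, and $W_i\in\mc W(V)$ by Lemma~\ref{lem:square}.

Given $f$, there is an $i$ with $\|\varPi_if\|^2\geqslant\|f\|^2/d$. Along a sequence with $V^n\to W_i$, the numbers $\langle V^nf,f\rangle$ converge to $\langle W_if,f\rangle\geqslant c\|f\|^2/d$. This proves Eq.~\eqref{eq:main}.
\end{proof}

\begin{remark}
For $d=1$, the theorem says that $V^n\to\kappa\,\Id$ weakly along some sequence, with $\kappa\geqslant c(1,N)$. The constant is obtained by compactness, and we have no explicit value for it. \exend
\end{remark}

The times $n_k(m)$ are bounded combinations of two consecutive denominators. This allows us to add an absolutely continuous phase, by the argument of \cite{GLL}.

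\begin{coro}\label{coro:ac}
Let $\alpha$ be irrational, and let $g\colon\T\to\R$ be piecewise absolutely continuous, with at most $N$ discontinuities and $\int_{\T}g'(x)\dd x=0$. Then the operator $Vf(x)=\ee^{2\pi\ii g(x)}f(x+\alpha)$ on $L^2(\T)$ satisfies Eq.~\eqref{eq:main} with $d=1$, and so it has singular spectrum.
\end{coro}

\begin{proof}
Since $\int g'=0$, we can write $g=a+b$, where $a$ is absolutely continuous on $\T$ with mean zero and $b$ is a step function with at most $N$ discontinuities. Let $a_n(x)=\sum_{l=0}^{n-1}a(x+l\alpha)$. We claim that $a_{q_k}\to0$ uniformly. This holds for trigonometric polynomials with mean zero, since they are coboundaries of trigonometric polynomials. They approximate $a$ in total variation, so the claim follows from the Denjoy--Koksma inequality $\|a_{q_k}\|_\infty\leqslant\operatorname{Var}(a)$; see \cite{Herman}.

Hence, $a_{n_k(m)}\to0$ uniformly for each fixed $m$. Along $n_k(m)$, the powers of $V$ thus have the same weak limits as those of the operator of $(\alpha,\ee^{2\pi\ii b})$. By the proof of Theorem~\ref{thm:main}, one of these limits is a scalar of modulus at least $\sqrt c$. Now apply Lemma~\ref{lem:square}.
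\end{proof}

The condition $\int g'=0$ cannot be dropped, as Anzai's example $g(x)=x$ shows.

\subsection{Compact group extensions}

Let $G$ be a compact metrisable group and $\varphi\colon\T\to G$ a step function. The skew product
\[
T_\varphi(x,g)=(x+\alpha,\,g\varphi(x))
\]
preserves the product of Lebesgue and Haar measure on $\T\times G$. We assume neither that $G$ is abelian nor that $T_\varphi$ is ergodic.

\begin{coro}\label{coro:group}
For every irrational $\alpha$ and every step function $\varphi\colon\T\to G$, the Koopman operator of $T_\varphi$ has no non-zero mixing vector. In particular, $T_\varphi$ and all its factors have singular spectrum.
\end{coro}

\begin{proof}
Let $\pi\colon G\to U(d)$ be an irreducible representation, and let $V_\pi$ be the operator of the step cocycle $(\alpha,\pi\circ\varphi)$. For $1\leqslant a\leqslant d$ and $f\in L^2(\T;\C^d)$, set $F(x,g)=\sqrt d\,e_a^*\pi(g)f(x)$. The map $f\mapsto F$ is an isometry, and it intertwines $V_\pi$ with the Koopman operator. By the Peter--Weyl theorem, $L^2(\T\times G)$ is the orthogonal sum of the images of these maps, as $a$ varies and $\pi$ runs through representatives of the irreducible representations. The components of a mixing vector are mixing, so they all vanish by Theorem~\ref{thm:main}.
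\end{proof}

Taking $G$ to be a symmetric group shows that every interval exchange of the form $(x,i)\mapsto(x+\alpha,\sigma(x)i)$, with $\alpha$ irrational and $\sigma$ a step function of permutations, has singular spectrum. This includes the two-point extensions of \cite{Veech69} for all parameters.

\begin{example}[Diffraction]
Let $\alpha$ be irrational, $\varphi\colon\T\to U(1)$ a step function and $x\in\T$. Consider the weighted Dirac comb $\sum_{n\in\Z}w_n\delta_n$ with $w_n=\varphi_n(x)$. Since $\overline{w_j}\,w_{j+m}=\varphi_m(x+j\alpha)$, equidistribution gives
\[
\lim_{L\to\infty}\frac1{2L+1}\sum_{j=-L}^{L}\overline{w_j}\,w_{j+m}=\int_{\T}\varphi_m(y)\dd y=\langle V^m\bbo,\bbo\rangle .
\]
By Theorem~\ref{thm:main}, the diffraction of this comb is singular. For the cocycle of Example~\ref{ex:half}, the weights are $w_n=(-1)^{\lfloor2x\rfloor+\lfloor2(x+\alpha)\rfloor+\cdots+\lfloor2(x+(n-1)\alpha)\rfloor}$ for $n\geqslant1$. \exend
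\end{example}

\subsection{Flows on torus covers}

A \emph{torus cover} is a compact translation surface $X$ whose flat structure is pulled back from a flat torus by a finite branched covering. The branch points may be in arbitrary position. Square-tiled surfaces are the case of a single branch point.

\begin{theorem}\label{thm:flow}
On every torus cover, the straight-line flow in every direction has singular spectrum with respect to area.
\end{theorem}

\begin{proof}
Let $d$ be the degree of the covering. If the flow on the torus is periodic with period $t_0$, the flow on $X$ is almost everywhere the identity at time $d!\,t_0$. Its spectrum is then pure point.

Otherwise, after a linear change of coordinates and a rescaling of time, the torus is $\T^2$ and the flow on it is $(x,y)\mapsto(x+\alpha t,y+t)$ with $\alpha$ irrational. We may assume that the circle $y=0$ contains no branch point. Label the $d$ sheets above this circle continuously over $x\in[0,1)$. On these sheets, the time-one map has the form $(x,i)\mapsto(x+\alpha,\sigma(x)i)$. The permutation $\sigma(x)$ can only change at $x=0$, at $x=-\alpha$, and at the finitely many points whose orbit meets a branch point within one unit of time. So $\sigma$ is a step function. The flow is the suspension of this map under the constant roof $1$.

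Its time-one Koopman operator is therefore $V\otimes\Id$ on $L^2(\T;\C^d)\otimes L^2([0,1))$, where $V$ belongs to a step cocycle of permutation matrices. With the notation of Theorem~\ref{thm:main}, we have $W_i\otimes\Id\in\mc W(V\otimes\Id)$ and $W_i\otimes\Id\geqslant c\,\varPi_i\otimes\Id$. It follows as before that $V\otimes\Id$ has no non-zero mixing vector. A vector with absolutely continuous spectral measure for the flow would be mixing for the time-one map, so it must be zero.
\end{proof}

\begin{example}[Billiards]
Let $P$ be a polygon made of finitely many squares of the unit grid. The billiard in $P$, restricted to a direction and its reflections, unfolds to a straight-line flow on four reflected copies of $P$. These copies form a branched cover of $\R^2/(2\Z)^2$; compare \cite{Gutkin}. By Theorem~\ref{thm:flow}, every such directional billiard flow has singular spectrum. \exend
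\end{example}

The rotation in the base enters our argument in two places. Its eigenfunctions make the weak limits in Lemma~\ref{lem:limits} multiplication operators. Its translation invariance confines the graph of each iterate to a single line $L_\tau$, which keeps the recursion finite-dimensional. Neither property is available for a general interval exchange, and the following strengthening of Katok's theorem is left open.

\begin{question}
Is it true that no interval exchange transformation has a non-zero mixing vector?
\end{question}

\begin{thebibliography}{99}

\bibitem{Anzai}
H.~Anzai, \emph{Ergodic skew product transformations on the torus}, Osaka Math. J. \textbf{3} (1951), 83--99.

\bibitem{BGa}
M.~Baake and F.~G\"ahler, \emph{Pair correlations of aperiodic inflation rules via renormalisation: some interesting examples}, Topology Appl. \textbf{205} (2016), 4--27.

\bibitem{BGKMM}
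M.~Baake, F.~G\"ahler, A.~Klick, N.~Ma\~nibo and J.~Maz\'a\v{c}, \emph{Renormalisation techniques for inflation systems and some of their applications}, preprint (2026), arXiv:2606.19645.

\bibitem{BG-squiral}
M.~Baake and U.~Grimm, \emph{Squirals and beyond: substitution tilings with singular continuous spectrum}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 1077--1102.

\bibitem{GLL}
P.~Gabriel, M.~Lema\'nczyk and P.~Liardet, \emph{Ensemble d'invariants pour les produits crois\'es de Anzai}, M\'em. Soc. Math. France \textbf{47} (1991).

\bibitem{GP}
M.~Guenais and F.~Parreau, \emph{Valeurs propres de transformations li\'ees aux rotations irrationnelles par des fonctions en escalier}, preprint (2006), arXiv:math/0605250.

\bibitem{Gutkin}
E.~Gutkin, \emph{Billiards on almost integrable polyhedral surfaces}, Ergodic Theory Dynam. Systems \textbf{4} (1984), 569--584.

\bibitem{HP}
H.~Helson and W.~Parry, \emph{Cocycles and spectra}, Ark. Mat. \textbf{16} (1978), 195--206.

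\bibitem{Herman}
M.~R.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem{ILM}
A.~Iwanik, M.~Lema\'nczyk and C.~Mauduit, \emph{Piecewise absolutely continuous cocycles over irrational rotations}, J. London Math. Soc. (2) \textbf{59} (1999), 171--187.

\bibitem{KL}
A.~Kanigowski and M.~Lema\'nczyk, \emph{Spectral theory of dynamical systems}, survey (2020), arXiv:2006.11616.

\bibitem{Katok}
A.~Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. \textbf{35} (1980), 301--310.

\bibitem{MRW}
N.~Ma\~nibo, D.~Rust and J.~J.~Walton, \emph{Spectral properties of substitutions on compact alphabets}, Bull. Lond. Math. Soc. \textbf{55} (2023), 2425--2445.

\bibitem{MN}
J.~Mathew and M.~G.~Nadkarni, \emph{A measure preserving transformation whose spectrum has Lebesgue component of multiplicity two}, Bull. London Math. Soc. \textbf{16} (1984), 402--406.

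\bibitem{Merrill}
K.~D.~Merrill, \emph{Cohomology of step functions under irrational rotations}, Israel J. Math. \textbf{52} (1985), 320--340.

\bibitem{Queffelec}
M.~Queff\'elec, \emph{Substitution Dynamical Systems---Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, Berlin, 2010.

\bibitem{Riley}
G.~W.~Riley, \emph{On spectral properties of skew products over irrational rotations}, J. London Math. Soc. (2) \textbf{17} (1978), 152--160.

\bibitem{Veech69}
W.~A.~Veech, \emph{Strict ergodicity in zero dimensional dynamical systems and the Kronecker--Weyl theorem mod $2$}, Trans. Amer. Math. Soc. \textbf{140} (1969), 1--33.

\bibitem{Veech84}
W.~A.~Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. \textbf{106} (1984), 1331--1359.

\end{thebibliography}

\end{document}
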